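\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{,}{,}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{\textbf{Regularity of the score function implies polynomial-time learning}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that Lipschitz regularity of the score is enough to make generative modeling tractable in high dimension. Our algorithm takes samples from an arbitrary distribution on $\R^d$ with a second moment. At any fixed Wasserstein accuracy per coordinate, it runs in time polynomial in $d$ and competes with every score model whose time-integrated Lipschitz constant is bounded, whatever the size of that model. The same algorithm learns every log-concave distribution in polynomial time, including the uniform distribution on any convex body. The proof rests on a dimension-free stability theorem for polynomial approximations of Lipschitz maps.
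\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Score-based generative modeling in high dimension}

A score-based generative model \citep{song} learns a distribution $p$ on $\R^d$ by undoing Gaussian noise. Let $X\sim p$, let $G$ be an independent standard Gaussian vector, and write
\[
p_\tau=\mathrm{Law}\big(e^{-\tau}X+\sqrt{1-e^{-2\tau}}\,G\big),\qquad s(\tau,x)=\nabla\log p_\tau(x)
\]
for the Ornstein--Uhlenbeck flow of $p$ and its score. Given an approximation $\tilde s$ of $s$, one generates samples by running this flow backward. Gr\"onwall's lemma bounds the resulting Wasserstein error by the score matching error of $\tilde s$, multiplied by the exponential of a time-integrated Lipschitz constant.

This analysis does not say how $\tilde s$ is found. The usual answer combines higher-order smoothness with approximation theory, and it requires networks and sample sizes that are exponential in the dimension. We ask whether the Lipschitz regularity needed by the sampler already suffices to learn $p$, with a number of samples and a running time polynomial in $d$.

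We normalize the data so that $\E|X|^2$ is of order $d$, and we look for a generator whose law $\hat p$ satisfies
\[
W_2(\hat p,p)\le\epsilon\sqrt d .
\]
This is a root mean square error of $\epsilon$ per coordinate. Memorizing the data does not achieve it: even for a standard Gaussian, the empirical measure needs $e^{cd}$ points. Total variation, on the other hand, is out of reach for the distributions we treat, since learning a convex body in that metric requires $2^{c\sqrt d}$ samples \citep{gr}.

\subsection{Previous works and contributions}

\citet{ste25} proves that the one-sided Lipschitz constant of the score is integrable in time for log-H\"older perturbations of strongly log-concave measures, extending \citet{bp}. That paper also approximates the score by networks with $\epsilon^{-d}$ parameters at resolution $\epsilon$, in line with the minimax theory of \citet{oko}. The Lipschitz estimates are made dimension-free in \citet{ste26}, where the learning error remains an input of the sampling bounds. Statistical rates that avoid the ambient dimension are known under low-dimensional structure \citep{cbb,wucai}.

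Guarantees that include the cost of learning the score have mostly concerned Gaussian mixtures. \citet{gkl} and \citet{cks} treat them by piecewise polynomial regression in the noisy observation. Polynomial regression of Lipschitz functions under log-concave measures is studied by \citet{bk}, and \citet{biz} shows that the Gaussian approximation rate holds for strongly log-concave measures. These methods need polynomials to approximate well under the law of the noisy data. For general log-concave laws the known rate is only logarithmic in the degree, already on the line. For an arbitrary law, polynomials need not even be integrable.

Our contributions are the following.
\begin{itemize}
\item Theorem~\ref{thm:oracle} is an oracle inequality that holds for every distribution with a second moment. If some Lipschitz model has a small score matching error, then $p$ is learned in polynomial time. The model is not given to the algorithm and need not have a short description.
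\item Theorem~\ref{thm:lc} shows that the same algorithm learns all log-concave distributions in polynomial time. It assumes no strong convexity, smoothness or sub-Gaussian tails.
\item Theorem~\ref{thm:transfer} is the approximation result behind both. A Lipschitz map of a Gaussian process has a polynomial approximation that stays accurate under adapted perturbations of the process that preserve its low moments.
\end{itemize}

The algorithm regresses the data on the residuals of its own earlier regressions. These residuals approximate the innovation process of stochastic localization \citep{eldan}, and the map being learned is essentially the Brownian transport map of \citet{ms}. Several tools come from elsewhere. The use of matched moments in place of a distributional assumption appears in testable learning \citep{gkk}. We also use the interpolation argument of \citet{stein} for the analyticity of semigroups, a truncated Taylor series after a conformal change of variable as in \citet{barvinok}, and Lindeberg's replacement scheme. For Theorem~\ref{thm:lc} we use the covariance estimates of \citet{guan} and \citet{kl}.

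\subsubsection*{Organisation of the paper}
\begin{itemize}
\item Section~\ref{sec:main} states the two learning theorems.
\item Section~\ref{sec:est} describes the algorithm and states the approximation theorem.
\item Section~\ref{sec:proof} proves Theorem~\ref{thm:oracle}. Its auxiliary results, including Theorem~\ref{thm:transfer}, are proved in Appendix~\ref{app:details}.
\item Appendix~\ref{app:lc} proves Theorem~\ref{thm:lc}.
\end{itemize}

\subsection{Preliminaries and notations}

Throughout, $d\ge2$, and $C$ is a universal constant whose value may change. We write $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm, $\|\cdot\|_\op$ for the operator norm and $\gamma$ for the standard Gaussian measure in any dimension. For a random vector or matrix $M$ with $d$ rows, we use the \emph{normalized} norms
\[
\|M\|_m=\Big(\frac1d\,\E\tr\,(MM^*)^{m/2}\Big)^{1/m},\qquad\text{so that}\qquad \|M\|_2^2=\frac1d\,\E|M|^2 .
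\]
They increase with $m$ and satisfy H\"older's inequality. The second formula also defines $\|\cdot\|_2$ for tensors, and $\langle\cdot,\cdot\rangle$ is the corresponding inner product. The norm of a deterministic function is that of its value at a standard Gaussian point. Running times count real arithmetic operations, evaluations of elementary functions and Gaussian draws.

It is convenient to index the noise level by the signal-to-noise ratio. Let $W$ be a Brownian motion independent of $X$, and let
\[
\theta_t=tX+W_t,\qquad \mathcal F_t=\sigma(\theta_r:r\le t).
\]
Given $\mathcal F_t$, the law of $X$ is proportional to $e^{\theta_t\cdot y-t|y|^2/2}p(dy)$. We denote its mean by $a_t=a(t,\theta_t)$ and its covariance by $A_t=A(t,\theta_t)$, so that $A=\nabla_\theta a$. By the innovation theorem of filtering theory,
\begin{equation}\label{eq:innov}
B_t=\theta_t-\int_0^ta_r\,dr
\end{equation}
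is an $(\mathcal F_t)$-Brownian motion. Comparing $a_t$ with the estimator $\theta_t/t$ gives
\begin{equation}\label{eq:mmse}
\|X-a_t\|_2\le t^{-1/2}.
\end{equation}
Put $t=(e^{2\tau}-1)^{-1}$ and $\beta=\sqrt{t(1+t)}$. Then $\theta_t/\beta\sim p_\tau$, and Tweedie's formula gives
\begin{equation}\label{eq:tweedie}
s(\tau,x)+x=\beta\,a(t,\beta x)-tx,\qquad \nabla s(\tau,x)+\Id=\beta^2A(t,\beta x)-t\,\Id,\qquad dt=-2\beta^2d\tau .
\end{equation}

\section{Polynomial-time learning}\label{sec:main}

\subsection{Competing with all Lipschitz score models}

Our first result requires only a normalization of the data.

\begin{assumption}\label{as:mom}
The distribution $p$ satisfies $\int|x|^2dp(x)\le2d$.
\end{assumption}

For $\epsilon\in(0,1/2)$ and $\Lambda\ge0$, let $\mathcal S_{\epsilon,\Lambda}$ be the set of all measurable maps $\tilde s:[\epsilon^2,\infty)\times\R^d\to\R^d$ such that
\[
\int_{\epsilon^2}^\infty\Lip\big(\tilde s(\tau,\cdot)+\Id\big)\,d\tau\le\Lambda .
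\]
The score matching error of such a model is
\[
\mathcal E(\tilde s)=\Big(\int_{\epsilon^2}^\infty\!\!\int|\tilde s(\tau,x)-s(\tau,x)|^2\,dp_\tau(x)\,d\tau\Big)^{1/2}.
\]

\begin{theorem}[Oracle inequality in polynomial time]\label{thm:oracle}
There is an algorithm which, given $\epsilon$, $\Lambda$ and independent samples from any $p$ satisfying Assumption~\ref{as:mom}, uses at most
\[
d^{\,\exp\left(C(\Lambda+\log(1/\epsilon))^2\right)}
\]
samples and operations, and returns a polynomial map $\hat q$ such that, with probability at least $0.9$,
\[
W_2(\hat q_\#\gamma,\,p)\le C\epsilon\sqrt d+\Big(\frac{e^\Lambda}{\epsilon}\Big)^{C}\inf_{\tilde s\in\mathcal S_{\epsilon,\Lambda}}\mathcal E(\tilde s).
\]
\end{theorem}

The proof is given in Section~\ref{sec:proof}. The right-hand side has the form of the usual guarantee for a sampler that is \emph{handed} the best model $\tilde s$: an early stopping term, plus the score error times a Gr\"onwall factor. Up to the power of that factor, the same guarantee is thus available from samples alone. A new sample is generated by evaluating $\hat q$ once at a Gaussian vector.

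In particular, a one-sided Lipschitz bound on the true score implies efficient learning, even when the data are perturbed in Wasserstein distance.

\begin{corollary}\label{cor:osl}
Let $L\ge1$, and let $p'$ be a distribution whose score $s'$ satisfies
\begin{equation}\label{eq:osl}
\sup_{x\in\R^d}\lambda_{\max}\big(\nabla s'(\tau,x)+\Id\big)\le\frac{L}{e^{2\tau}-1}\qquad\text{for all }\tau>0 .
\end{equation}
For every $p$ satisfying Assumption~\ref{as:mom}, the algorithm with $\Lambda=L\log(1/\epsilon)$ achieves, with probability at least $0.9$,
\[
W_2(\hat q_\#\gamma,\,p)\le C\epsilon\sqrt d+\epsilon^{-CL}\,W_2(p,p').
\]
\end{corollary}

The proof is given in Section~\ref{app:cor}. Condition \eqref{eq:osl} is weaker than the conclusion of Theorem~1 in \citet{ste25}. It holds with a dimension-free $L$ for log-H\"older perturbations of strongly log-concave measures, as we recall in the same section.

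\subsection{Log-concave distributions}

For a general log-concave law one only has $\nabla s\preceq0$, which does not give an integrable bound on $\nabla s+\Id$ as $\tau\to\infty$. We show that it is enough to control most of the eigenvalues at large noise.

\begin{assumption}\label{as:lc}
The distribution $p$ has a log-concave density and satisfies $\int xx^\top dp(x)\preceq\Id$.
\end{assumption}

\begin{theorem}[Learning log-concave distributions]\label{thm:lc}
There is an algorithm which, given $\epsilon\in(0,1/2)$ and independent samples from any $p$ satisfying Assumption~\ref{as:lc}, uses at most $d^{\,\exp(C\log^2(1/\epsilon))}$ samples and operations, and returns a polynomial map $\hat q$ such that, with probability at least $0.9$,
\[
W_2(\hat q_\#\gamma,\,p)\le\epsilon\sqrt d .
\]
\end{theorem}

The proof is given in Appendix~\ref{app:lc}. Every log-concave density satisfies Assumption~\ref{as:lc} after an affine change of variables, which can be estimated from the empirical mean and covariance. The theorem therefore covers the uniform measure on any convex body in isotropic position, with no membership oracle. The exponents of $d$ in both theorems are far too large for practical use, and we do not claim that their dependence on $\epsilon$ and $\Lambda$ is optimal.

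\section{The estimator and stable polynomial approximation}\label{sec:est}

\subsection{The algorithm}\label{sec:algo}

If the score is Lipschitz, then $a_t$ is a Lipschitz function of the Brownian motion $B$, and hence close to a polynomial of low degree in $B$. We cannot regress on $B$, since \eqref{eq:innov} involves the unknown $a_r$ for $r<t$. We use instead the residual $\theta_t-\int_0^t\hat a_r\,dr$, where $\hat a_r$ are the estimates already computed.

The algorithm has a precision parameter $\delta\in(0,1/2)$, from which we define
\begin{equation}\label{eq:param}
N=\lfloor\delta^{-1}\rfloor,\quad J=\lceil\delta^{-9}\rceil,\quad n=NJ,\quad m=2\lceil7\log_2(1/\delta)\rceil,\quad k=\lceil(2\delta^{-3})^{2m}\rceil,\quad K=mk .
\end{equation}
It also has a horizon $T\in[1,N]$. Let $\Delta=T/N$ and $t_i=i\Delta$. The intervals $[t_{i-1},t_i]$, $i\le N$, are called \emph{blocks}. Each block is cut into $J$ equal \emph{cells}, giving cells $I_1,\dots,I_n$. Cell $j$ lies in block $i(j)=\lceil j/J\rceil$.

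Let $R=(ndK)^{c_1K}$, and let $h$ be the largest number at most $R^{-c_2K}$ such that $\Delta/J$ is an integer multiple of $h$. Here $c_1,c_2$ are large universal constants. For $z\in(\R^d)^n$, define the feature vector
\[
\varphi(z)=\big(\cos(\nu\cdot z/R),\ \sin(\nu\cdot z/R)\big)_{\nu\in\mathbb Z^{nd},\ |\nu|_1\le K}.
\]
These features are bounded substitutes for the monomials of degree at most $K$. The state of a trajectory is $Z_t=(Z_t^1,\dots,Z_t^n)$, where
\[
Z_t^j=\sqrt{J/\Delta}\int_{I_j\cap[0,t]}(d\theta_r-\hat a_r\,dr).
\]
Each occurrence of $\widehat\E$ below is an average over a fresh batch of $\lceil h^{-9}\rceil$ data points. For each point we simulate $W$ on the grid $h\mathbb N$ and compute $Z$ with the matrices found so far.

\begin{enumerate}
\item For $t=0,h,\dots,T-h$, compute the ridge regression
\[
\Theta_t=\argmin_\Theta\ \widehat\E|X-\Theta\varphi(Z_t)|^2+h|\Theta|^2,
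\]
and set $\hat a_r=\Theta_t\varphi(Z_t)$ for $r\in[t,t+h)$.
\item Put $\hat\xi=R\sin(Z_T/R)$, coordinate by coordinate. With $(\mathrm{He}_\alpha)$ the orthonormal Hermite basis on $\R^{nd}$ and one last batch, return
\[
\hat q=\sum_{|\alpha|\le k}\widehat\E\big[X\,\mathrm{He}_\alpha(\hat\xi)\big]\,\mathrm{He}_\alpha .
\]
\end{enumerate}

The number of samples and operations is at most
\begin{equation}\label{eq:cost}
h^{-C}\le d^{\,\exp(C\log^2(1/\delta))}.
\end{equation}

\subsection{Polynomials that tolerate adapted errors}

The vector $\hat\xi$ differs from the normalized increments of $B$ by an error of order $\sqrt d$. In general a polynomial approximation does not survive such an error. For instance, $(|x|^2-d)/\sqrt d$ is of order one at a Gaussian point, but of order $\eta\sqrt d$ after a dilation by $1+\eta$. Two properties of $\hat\xi$ prevent this: it is adapted, and the normal equations of the regressions force its low moments to be nearly Gaussian.

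\begin{assumption}\label{as:match}
The $\R^d$-valued sequences $(\xi_j)_{1\le j\le n}$ and $(\hat\xi_j)_{1\le j\le n}$ are adapted to a filtration $(\mathcal G_j)_{0\le j\le n}$. Each $\xi_j$ is standard Gaussian and independent of $\mathcal G_{j-1}$. For every real polynomial $w$ of degree at most $K$,
\begin{equation}\label{eq:match}
\Big|\E w(\hat\xi)-\int w\,d\gamma\Big|\le\delta^{14}\int|w|\,d\gamma .
\end{equation}
\end{assumption}

For $x\in(\R^d)^n$, let $\bar x\in(\R^d)^N$ be the vector of normalized block sums, $\bar x_i=J^{-1/2}\sum_{j:\,i(j)=i}x_j$. For an $\R^d$-valued function, $\partial_i$ denotes the $d\times d$ Jacobian in the $i$-th vector variable.

\begin{theorem}[Stable polynomial approximation]\label{thm:transfer}
Take the parameters \eqref{eq:param}. Let $F:(\R^d)^N\to\R^d$ belong to $W^{1,2}(\gamma)$, with $\|\partial_iF\|_m\le L_i$ for all $i$, and put $H=\max(\|F\|_2,L_1,\dots,L_N)$. There is a polynomial map $Q:(\R^d)^n\to\R^d$ of degree at most $k$, involving only the blocks on which $F$ depends, such that under Assumption~\ref{as:match} we have $\|Q(\xi)-F(\bar\xi)\|_2\le2\delta H$ and
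\[
\|Q(\hat\xi)-F(\bar\xi)\|_2\le\frac{13}{\sqrt J}\sum_{j=1}^nL_{i(j)}\|\hat\xi_j-\xi_j\|_2+C\delta H .
\]
\end{theorem}

The proof is given in Section~\ref{app:transfer}. Up to the factor $13$, the first term is the bound that $F$ itself would obey if it were $L_i$-Lipschitz in its $i$-th variable. This factor depends neither on the dimension nor on the degree. We can therefore raise the degree to reduce the approximation error without worsening the Gr\"onwall factor.

\section{Proof of Theorem~\ref{thm:oracle}}\label{sec:proof}

\subsection{Preliminaries}

We condition on the training batches and let $(X,W)$ be a fresh pair. Define
\[
e(t)=\|a_t-\hat a_t\|_2,\qquad \xi_j=\sqrt{J/\Delta}\int_{I_j}dB_r,\qquad\text{so that}\qquad\bar\xi_i=\frac{B_{t_i}-B_{t_{i-1}}}{\sqrt\Delta}.
\]
The next proposition lists what the regressions achieve. It uses no regularity of $p$.

\begin{proposition}\label{prop:reg}
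Under Assumption~\ref{as:mom}, the following statements hold together with probability at least $0.95$.
\begin{enumerate}
\item[(i)] The vector $\hat\xi$ satisfies \eqref{eq:match}.
\item[(ii)] For all $t<T$ we have $e(t)\le2$. If $Q$ is a polynomial map of degree at most $k$ involving only cells contained in $[0,t]$, then
\[
e(t)\le\|a_t-Q(\hat\xi)\|_2+\delta(1+\|Q\|_2).
\]
\item[(iii)] For every polynomial map $Q$ of degree at most $k$,
\[
\|\hat q-Q\|_2\le2\|X-Q(\hat\xi)\|_2+\delta(1+\|Q\|_2).
\]
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{app:reg}. From now on we work on this event.

\subsection{Propagation of the error}

\begin{proposition}\label{prop:master}
Let $t\in(0,T)$. Let $F\in W^{1,2}(\gamma)$ depend only on the blocks contained in $[0,t]$, with $\|\partial_iF\|_m\le\sqrt\Delta\,\ell_i$. For a large enough universal constant $C$, the quantity
\[
\mathcal R(t,F)=C\|a_t-F(\bar\xi)\|_2+C\delta\big(1+\max_i\ell_i\big)+13\sum_{i:\,t_i\le t}\ell_i\int_{t_{i-1}}^{t_i}e(r)\,dr
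\]
satisfies
\[
e(t)\le\mathcal R(t,F)\qquad\text{and}\qquad d^{-1/2}\,W_2(\hat q_\#\gamma,p)\le3t^{-1/2}+3\mathcal R(t,F).
\]
\end{proposition}

\begin{proof}
Assumption~\ref{as:match} holds with $\mathcal G_j=\mathcal F_{j\Delta/J}$. By \eqref{eq:innov}, we have $Z_T^j-\xi_j=\sqrt{J/\Delta}\int_{I_j}(a_r-\hat a_r)\,dr$. The function $x\mapsto R\sin(x/R)$ is $1$-Lipschitz and differs from $x$ by at most $|x|^3/(6R^2)$. Hence
\[
\|\hat\xi_j-\xi_j\|_2\le\sqrt{J/\Delta}\int_{I_j}e(r)\,dr+R^{-2}.
\]
Apply Theorem~\ref{thm:transfer} with $L_i=\sqrt\Delta\,\ell_i$ for $t_i\le t$ and $L_i=0$ otherwise. Here $H\le\sqrt2+\|a_t-F(\bar\xi)\|_2+\max_i\ell_i$ and $\|Q\|_2\le2H$. Since $nR^{-2}\le\delta$, we obtain
\[
\|a_t-Q(\hat\xi)\|_2+\delta(1+\|Q\|_2)\le\mathcal R(t,F),\qquad\|a_t-Q(\xi)\|_2\le\mathcal R(t,F).
\]
The first claim now follows from Proposition~\ref{prop:reg}(ii). For the second, the pair $(\hat q(\xi),X)$ is a coupling of $\hat q_\#\gamma$ and $p$, and
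\[
\|\hat q(\xi)-X\|_2\le\|\hat q-Q\|_2+\|Q(\xi)-a_t\|_2+\|a_t-X\|_2 .
\]
We conclude with Proposition~\ref{prop:reg}(iii) and \eqref{eq:mmse}.
\end{proof}

\subsection{Final estimate on $W_2(\hat q_\#\gamma,p)$}

Run the algorithm with $T=(e^{2\epsilon^2}-1)^{-1}$ and $\delta=(\epsilon e^{-\Lambda})^{72}$. Then $T\ge1$, $(3\epsilon^2)^{-1}\le T\le(2\epsilon^2)^{-1}$ and $\Delta\le\delta/\epsilon^2$. The cost is given by \eqref{eq:cost}.

Fix $\tilde s\in\mathcal S_{\epsilon,\Lambda}$ with $\mathcal E(\tilde s)<\infty$. Define $b(t,\cdot)$ from $\tilde s$ by the first formula of \eqref{eq:tweedie}, and put
\[
\ell(t)=\Lip b(t,\cdot),\qquad\eta(t)=\|b(t,\theta_t)-a_t\|_2 .
\]
The change of variables in \eqref{eq:tweedie} gives $\int_0^T\eta^2=2\mathcal E(\tilde s)^2/d$, and
\[
\int_0^T\ell\le\Lambda':=2\Lambda+\log(1+T),\qquad\bar\eta:=\int_0^T\eta\le\frac{\mathcal E(\tilde s)}{\epsilon\sqrt d},\qquad T\le e^{\Lambda'}\le\Big(\frac{e^\Lambda}{\epsilon}\Big)^2 .
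\]
Let $\underline t$ be the largest $t_i$ that does not exceed $t$, and let $Y$ solve
\[
Y_t=\int_0^tb(r,Y_r)\,dr+B_{\underline t}.
\]
The solution exists and is unique, because $\ell$ is integrable and so is $|b(r,0)|\le\E|b(r,\theta_r)|+\ell(r)\E|\theta_r|$. We can write $b(t,Y_t)=F_t(\bar\xi)$, where $F_t$ depends only on the blocks contained in $[0,t]$. By Gr\"onwall's lemma, $F_t$ is $\sqrt\Delta\,\ell_i$-Lipschitz in its $i$-th variable, with $\ell_i=\ell(t)\exp\int_{t_i}^t\ell$. Comparing with \eqref{eq:innov}, the same lemma gives $\|Y_t-\theta_t\|_2\le e^{\Lambda'}(\sqrt\Delta+\bar\eta)$. With $\kappa=\sqrt\Delta+\bar\eta+\delta$, it follows that
\[
\|a_t-F_t(\bar\xi)\|_2\le\eta(t)+\ell(t)e^{\Lambda'}\kappa .
\]
Proposition~\ref{prop:master} therefore yields
\begin{equation}\label{eq:volt}
e(t)\le\mathcal R(t,F_t)\le g(t)+13\,\ell(t)\,y(t),
\end{equation}
where
\[
g(t)=C\big(\eta(t)+\delta+\ell(t)e^{\Lambda'}\kappa\big),\qquad y(t)=\int_0^t\exp\Big(\int_r^t\ell\Big)\,e(r)\,dr .
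\]
Thus $y'=e+\ell y\le g+14\ell y$ almost everywhere, and so $y\le e^{14\Lambda'}\int_0^Tg\le Ce^{16\Lambda'}\kappa$.

By Markov's inequality, there is $t\in(T/2,T)$ with $\eta(t)\le6\bar\eta$ and $\ell(t)\le6\Lambda'$. For this $t$, \eqref{eq:volt} gives $\mathcal R(t,F_t)\le Ce^{17\Lambda'}\kappa$. The second part of Proposition~\ref{prop:master} then gives
\[
d^{-1/2}\,W_2(\hat q_\#\gamma,p)\le C\epsilon+C\Big(\frac{e^\Lambda}{\epsilon}\Big)^{34}\Big(\frac{\sqrt\delta}{\epsilon}+\frac{\mathcal E(\tilde s)}{\epsilon\sqrt d}\Big)\le C\epsilon+C\Big(\frac{e^\Lambda}{\epsilon}\Big)^{35}\frac{\mathcal E(\tilde s)}{\sqrt d}.
\]
The event of Proposition~\ref{prop:reg} does not depend on $\tilde s$, so we may take the infimum. \qed

\appendix

\section{Details of the proof of Theorem~\ref{thm:oracle}}\label{app:details}

\subsection{Proof of Theorem~\ref{thm:transfer}}\label{app:transfer}

By homogeneity we assume $H=1$.

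\subsubsection{A polynomial with controlled Jacobians}

Let $\Pi_l$ be the projection on the $l$-th Hermite chaos, and let $P_z=\sum_lz^l\Pi_l$ for complex $|z|<1$. On the unit disc, define
\[
\psi(\zeta)=\tanh\big(\tfrac2m\operatorname{artanh}\zeta\big).
\]

\begin{lemma}\label{lem:lens}
For $|\zeta|<1$ and every $d\times d$ matrix-valued function $M$, we have $\|P_{\psi(\zeta)}M\|_m\le\|M\|_m$.
\end{lemma}

\begin{proof}
The map $\tanh$ sends the strip $|\operatorname{Im}|<\pi/4$ onto the unit disc. So $\psi(\zeta)=\tanh(x+2\mathrm i\phi/m)$ with $x\in\R$ and $|\phi|<\pi/4$. On the strip $0\le\operatorname{Re}v\le1$, consider the family $P_{z(v)}$ with $z(v)=\tanh(x+\mathrm i\phi v)$. It is an analytic family of contractions for $\|\cdot\|_2$, since $|z(v)|<1$. When $\operatorname{Re}v=0$, the number $z(v)$ is real. Then $P_{z(v)}$ is an averaging operator by Mehler's formula, so it contracts $\operatorname{ess\,sup}\|M\|_\op$. The norms $\|\cdot\|_m$ form a complex interpolation scale, and Stein's interpolation theorem at $v=2/m$ gives the claim.
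\end{proof}

\begin{lemma}\label{lem:poly}
Let $\omega=\delta^3$. There is a real polynomial map $q$ of degree at most $k$, involving only the variables on which $F$ depends, such that
\[
\|q-F\|_2\le2\delta,\qquad\|\partial_iq\|_m\le2L_i,\qquad\|\nabla^2q\|_2^2\le N/\omega .
\]
\end{lemma}

\begin{proof}
Expand $P_{\psi(\zeta)}F=\sum_{l\ge0}b_l\zeta^l$. As $\psi(0)=0$ and $\psi$ has real Taylor coefficients, $b_l$ is a real linear combination of $\Pi_0F,\dots,\Pi_lF$. We have $\partial_iP_zF=zP_z\partial_iF$. Cauchy's estimates and Lemma~\ref{lem:lens} thus give $\|b_l\|_2\le1$ and $\|\partial_ib_l\|_m\le L_i$. Since $b_l$ has degree at most $l$, we also have $\|\nabla^2b_l\|_2^2\le l\|\nabla b_l\|_2^2\le lN$.

Let $\varrho\in(0,1)$ solve $\psi(\varrho)=1-\omega$, and set $q=\sum_{l\le k}b_l\varrho^l$. From $\frac{1-\varrho}{1+\varrho}=(\frac{\omega}{2-\omega})^{m/2}$ we get $1-\varrho\ge(\omega/2)^{m/2}$. By the choice of $k$,
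\[
\sum_{l>k}l\varrho^l\le\frac1k\sum_{l\ge1}l^2\varrho^l\le\frac{2}{k(1-\varrho)^3}\le\omega .
\]
So $D=q-P_{1-\omega}F$ satisfies $\|D\|_2\le\omega$, $\|\partial_iD\|_m\le\omega L_i$ and $\|\nabla^2D\|_2\le\omega\sqrt N$. Finally, $\sum_ll\|\Pi_lF\|_2^2=\|\nabla F\|_2^2\le N$, and the Hermite expansion gives
\[
\|P_{1-\omega}F-F\|_2^2\le\omega N\le\delta^2,\qquad\|\nabla^2P_{1-\omega}F\|_2^2\le N\sup_ll(1-\omega)^{2l}\le\frac{N}{4\omega}.
\]
Together with $\|\partial_iP_{1-\omega}F\|_m\le L_i$, these bounds prove the lemma.
\end{proof}

We take $Q(x)=q(\bar x)$, which proves the first assertion of the theorem. Note that $\|Q\|_2\le2$ and $\sum_j\|\partial_jQ\|_2^2\le4N$.

Let $E_j$ denote Gaussian integration in the variable $x_j$, and decompose
\[
Q=U_j+V_jx_j+\rho_j,\qquad U_j=E_jQ,\qquad V_j=E_j\partial_jQ .
\]
The polynomials $U_j$ and $V_j$ do not depend on $x_j$, and $\rho_j$ collects the Hermite terms of degree at least two in $x_j$. In particular $E_j\rho_j=0$ and $\|\rho_j\|_2\le\|\partial_j^2Q\|_2$. We have $\partial_jQ=J^{-1/2}\partial_{i(j)}q$ and $\partial_j^2Q=J^{-1}\partial_{i(j)}^2q$. Hence
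\begin{equation}\label{eq:Vrho}
\|V_j\|_m\le\mu_j:=\frac{2L_{i(j)}}{\sqrt J},\qquad\sigma^2:=\sum_j\|\rho_j\|_2^2\le\frac{N}{\omega J}\le\frac{\delta^4}{N}.
\end{equation}

\subsubsection{Replacing the variables one at a time}

In this subsection we assume that the moments of $\hat\xi$ of order at most $K$ are \emph{exactly} Gaussian. Define the hybrids
\[
Y^j=(\hat\xi_1,\dots,\hat\xi_j,\xi_{j+1},\dots,\xi_n),\qquad Q_j=Q(Y^j),\qquad 0\le j\le n .
\]
Since $(\xi_l)_{l>j}$ is standard Gaussian and independent of $\mathcal G_j$, each $Y^j$ also has Gaussian moments up to order $K$. In particular, $\|w(Y^j)\|_2=\|w\|_2$ for polynomial maps $w$ of degree at most $k$. We have
\begin{equation}\label{eq:step}
Q_j-Q_{j-1}=v_j+\rho_j(Y^j)-\rho_j(Y^{j-1}),\qquad v_j=V_j(Y^j)(\hat\xi_j-\xi_j).
\end{equation}
The matrix $V_j$ may have a few very large singular values, and the error $\hat\xi_j-\xi_j$ might a priori be aligned with them. The moment condition rules this out.

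\begin{lemma}\label{lem:lin}
We have $\|v_j\|_2\le2\mu_j\big(\|\hat\xi_j-\xi_j\|_2+2\delta^7\big)$.
\end{lemma}

\begin{proof}
We may assume $\mu_j>0$. Put $c=4\mu_j^2$ and $S_j=c\,(V_j^\top V_j/c)^{m/2}$. This is a positive semidefinite matrix polynomial that does not depend on $x_j$, and $V_j^\top V_j\preceq c\,\Id+S_j$ everywhere. Evaluating $S_j$ at $Y^j$, or equivalently at $Y^{j-1}$, we get
\[
|v_j|^2\le c|\hat\xi_j-\xi_j|^2+2\hat\xi_j^\top S_j\hat\xi_j+2\xi_j^\top S_j\xi_j .
\]
The two quadratic forms are the values of the polynomial $x_j^\top S_jx_j$ at $Y^j$ and at $Y^{j-1}$. Its degree is at most $m(k-1)+2\le K$. By \eqref{eq:Vrho}, both therefore have expectation $\int\tr S_j\,d\gamma\le dc\,2^{-m}\le dc\,\delta^{14}$.
\end{proof}

The triangle inequality is too crude for the remainders in \eqref{eq:step}. We bound them against $Q_0=Q(\xi)$ instead.

\begin{lemma}\label{lem:rem}
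For every $u\le n$,
\[
\Big|\sum_{j\le u}\big\langle\rho_j(Y^j)-\rho_j(Y^{j-1}),\,Q_0\big\rangle\Big|\le5\sigma\sqrt N .
\]
\end{lemma}

\begin{proof}
Let $w$ be a polynomial map of degree at most $k$ with $E_lw=0$. The vector $\xi_l$ is independent of the $\sigma$-field generated by $\mathcal G_{l-1}$ and $(\xi_j)_{j>l}$. So $w(Y^{l-1})$ is orthogonal to $(E_lQ)(\xi)$, and the Gaussian Poincar\'e inequality gives
\begin{equation}\label{eq:orth}
|\langle w(Y^{l-1}),Q_0\rangle|\le\|w\|_2\|Q-E_lQ\|_2\le\|w\|_2\|\partial_lQ\|_2 .
\end{equation}
Taking $w=\rho_l$ and summing, the terms $\rho_j(Y^{j-1})$ contribute at most $2\sigma\sqrt N$.

For the other terms, set $E_{n+1}=0$ and write
\[
\rho_j=\sum_{l=j+1}^{n+1}\rho_{j,l},\qquad\rho_{j,l}=(1-E_l)E_{j+1}\cdots E_{l-1}\rho_j .
\]
For fixed $j$, these polynomials are orthogonal in $L^2(\gamma)$. They are also orthogonal for fixed $l$: if $j<j'<l$, then $\rho_{j,l}$ does not depend on $x_{j'}$, while $E_{j'}\rho_{j',l}=0$. Therefore the polynomials $w_l=\sum_{j\le\min(u,l-1)}\rho_{j,l}$ satisfy $\sum_l\|w_l\|_2^2\le\sigma^2$.

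Since $\rho_{j,l}$ does not depend on $x_{j+1},\dots,x_{l-1}$, we have $\rho_{j,l}(Y^j)=\rho_{j,l}(Y^{l-1})$. Thus
\[
\sum_{j\le u}\rho_j(Y^j)=\sum_{l\le n+1}w_l(Y^{l-1}).
\]
We use \eqref{eq:orth} for $l\le n$ and the Cauchy--Schwarz inequality for $l=n+1$. The contribution is at most $\sigma(\|Q\|_2^2+4N)^{1/2}\le3\sigma\sqrt N$.
\end{proof}

Let $D=\max_u\|Q_u-Q_0\|_2$ and $\Sigma=\sum_j\|v_j\|_2$. All the $Q_u$ have the same norm. By \eqref{eq:step} and Lemma~\ref{lem:rem},
\[
\|Q_u-Q_0\|_2^2=-2\langle Q_u-Q_0,Q_0\rangle\le-2\sum_{j\le u}\langle v_j,Q_0\rangle+10\sigma\sqrt N .
\]
The polynomial $U_j+V_jx_j$ takes the value $f_j:=Q_{j-1}-\rho_j(Y^{j-1})$ at $Y^{j-1}$, and the value $f_j+v_j$ at $Y^j$. These two vectors have the same norm, so $2\langle v_j,f_j\rangle+\|v_j\|_2^2=0$. It follows that
\[
-2\langle v_j,Q_0\rangle=2\langle v_j,f_j-Q_0\rangle+\|v_j\|_2^2\le2\|v_j\|_2(D+\sigma)+\|v_j\|_2^2 .
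\]
Hence $D^2\le2\Sigma D+2\Sigma\sigma+\Sigma^2+10\sigma\sqrt N$. As $\sigma\sqrt N\le\delta^2$, this gives $(D-\Sigma)^2\le3\Sigma^2+11\delta^2$, and so $D\le3\Sigma+4\delta$. By Lemma~\ref{lem:lin} and $N\sqrt J\le2\delta^{-6}$, we conclude that
\begin{equation}\label{eq:exact}
\|Q(\hat\xi)-Q(\xi)\|_2\le\frac{12}{\sqrt J}\sum_jL_{i(j)}\|\hat\xi_j-\xi_j\|_2+C\delta .
\end{equation}

\subsubsection{From approximate to exact moments}

Now assume only \eqref{eq:match}, and put $\alpha=\delta^{14}$. By the Hahn--Banach theorem, there is a function $g$ with $|g|\le\alpha$ and $\E w(\hat\xi)=\int w(1+g)\,d\gamma$ for all $w$ of degree at most $K$. In particular $\int g\,d\gamma=0$.

Toss an independent coin. With probability $\alpha/(1+\alpha)$, replace $\hat\xi$ by an independent vector of law $(1-g/\alpha)\gamma$. Add the coin and this vector to every $\mathcal G_j$. The resulting sequence $\hat\xi'$ is adapted and has exactly Gaussian moments up to order $K$. Since $1-g/\alpha\le2$, we have
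\[
\|\hat\xi'_j-\xi_j\|_2^2\le\|\hat\xi_j-\xi_j\|_2^2+3\alpha,\qquad\|Q(\hat\xi)-Q(\xi)\|_2^2\le(1+\alpha)\|Q(\hat\xi')-Q(\xi)\|_2^2 .
\]
Applying \eqref{eq:exact} to $\hat\xi'$ completes the proof of Theorem~\ref{thm:transfer}. \qed

\subsection{Proof of Proposition~\ref{prop:reg}}\label{app:reg}

For $c_1$ large, the numbers $n$, $d$, $K$, $T$ and the number of features are all at most $R^{1/2}$. In particular $|\varphi|\le R^{1/2}$.

\textbf{The regressions.} Fix a grid time $t\in h\mathbb N$, condition on the earlier batches, and write $\varphi=\varphi(Z_t)$. Let $\Xi=\E[X\varphi^\top]$ and $\Gamma=\E[\varphi\varphi^\top]$. By Chebyshev's inequality, their empirical versions are within $h^3$ of them, except with probability $CR^2h^3$. A union bound over the $T/h$ grid times has total probability at most $0.01$. Outside this event, $\Theta_t$ is close to the population solution $\Theta^\star=\Xi(\Gamma+h\Id)^{-1}$:
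\[
|\Theta_t-\Theta^\star|\le h^2+|\Xi|h\le3Rh,\qquad\text{so}\qquad|\hat a_t-\Theta^\star\varphi|\le3R^2h .
\]
Comparing $\Theta^\star$ with $0$ gives $\E|X-\Theta^\star\varphi|^2+h|\Theta^\star|^2\le2d$. The normal equations read $\E[(X-\Theta^\star\varphi)\varphi^\top]=h\Theta^\star$. Therefore
\begin{equation}\label{eq:normal}
\|X-\hat a_t\|_2\le2,\qquad\big|\E[(X-\hat a_t)\varphi^\top]\big|\le CR^3\sqrt h .
\end{equation}
For $r\in[t,t+h)$ and any $\mathcal F_t$-measurable $Y$, we have $\|X-Y\|_2^2=\|X-a_r\|_2^2+\|a_r-Y\|_2^2$. This gives $e(r)\le2$. By minimality of $\Theta^\star$, it also gives
\begin{equation}\label{eq:ridge}
e(r)\le\|a_r-\Theta\varphi(Z_t)\|_2+\sqrt h\,|\Theta|+3R^2h\qquad\text{for every }\Theta .
\end{equation}

\textbf{Polynomials and features.} Let $w$ have degree at most $K$. Hypercontractivity gives $\|w\|_{L^2(\gamma)}\le C^K\|w\|_{L^1(\gamma)}$. Expanding the Hermite polynomials, the absolute values of the monomial coefficients of $w$ thus sum to at most $P\|w\|_{L^1(\gamma)}$, where $P=(ndK)^{CK}$. Consequently $w(R\sin(z/R))$ is a combination of the functions
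\[
\chi_\nu(z)=e^{\mathrm i\nu\cdot z/R},\qquad|\nu|_1\le K,
\]
with coefficients of total modulus at most $PR^K\|w\|_{L^1(\gamma)}$.

\textbf{Proof of (ii).} A cell contained in $[0,r]$ is also contained in $[0,t]$, where $t$ is the last grid time with $t\le r$. So $Q(\hat\xi)=\Theta\varphi(Z_t)$ for a matrix with $|\Theta|\le2PR^K\sqrt d\,\|Q\|_2$. The claim follows from \eqref{eq:ridge} for $c_2$ large.

\textbf{Proof of (i).} On the cell $I_j$, only $Z^j$ moves, and $dZ_r^j=\sqrt{J/\Delta}\,((X-\hat a_r)\,dr+dW_r)$. By It\^o's formula,
\[
\frac{d}{dr}\E\chi_\nu(Z_r)=-\frac{J|\nu_j|^2}{2\Delta R^2}\,\E\chi_\nu(Z_r)+\frac{\mathrm i\sqrt{J/\Delta}}{R}\,\nu_j\cdot\E\big[(X-\hat a_r)\chi_\nu(Z_r)\big].
\]
Here $J/\Delta\le n$ and $|\nu|\le R$. Let $t$ be the last grid time with $t\le r$. Then $\hat a_r=\hat a_t$, $\E|Z_r-Z_t|^2\le9ndh$, and $\chi_\nu$ is $1$-Lipschitz. By \eqref{eq:normal}, the last term has modulus at most $CR^4\sqrt h$. Integrating over $[0,T]$ gives
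\[
\Big|\E\chi_\nu(Z_T)-\int\chi_\nu\,d\gamma\Big|\le CR^5\sqrt h .
\]
Moreover, substituting $R\sin(z/R)$ for $z$ changes a monomial of degree at most $K$ by at most $(CK)^{K+3}R^{-2}$ in $L^1(\gamma)$. Hence
\[
\Big|\E w(\hat\xi)-\int w\,d\gamma\Big|\le P\Big(CR^{K+5}\sqrt h+(CK)^{K+3}R^{-2}\Big)\|w\|_{L^1(\gamma)} .
\]
This implies \eqref{eq:match} when $c_1$, and then $c_2$, are large enough.

\textbf{Proof of (iii).} Let $\bar q$ be defined as $\hat q$, with $\E$ in place of $\widehat\E$. Since $|\mathrm{He}_\alpha(\hat\xi)|\le PR^K$, Chebyshev's inequality gives $\|\hat q-\bar q\|_2\le\delta$ with probability at least $0.99$. For a polynomial map $w$ of degree at most $k$, we have $\langle\bar q,w\rangle=\langle X,w(\hat\xi)\rangle$. Applying (i) to $Q\cdot w$ and to $|w|^2$ gives
\[
\langle\bar q-Q,w\rangle\le\langle X-Q(\hat\xi),w(\hat\xi)\rangle+\delta\|Q\|_2\|w\|_2\le\big(2\|X-Q(\hat\xi)\|_2+\delta\|Q\|_2\big)\|w\|_2 .
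\]
We conclude by taking $w=\bar q-Q$. \qed

\subsection{Proof of Corollary~\ref{cor:osl}}\label{app:cor}

We may assume $W_2(p,p')<\infty$. By \eqref{eq:tweedie} and \eqref{eq:osl}, the symmetric matrix $\nabla s'+\Id$ lies between $-t\,\Id$ and $Lt\,\Id$. With $T=(e^{2\epsilon^2}-1)^{-1}$,
\[
\int_{\epsilon^2}^\infty\Lip(s'+\Id)\,d\tau\le\frac L2\log(1+T)\le L\log(1/\epsilon).
\]
De Bruijn's identity and the joint convexity of relative entropy give
\[
\mathcal E(s')^2\le\mathrm{KL}(p_{\epsilon^2}\,|\,p'_{\epsilon^2})\le\frac T2\,W_2(p,p')^2 .
\]
Theorem~\ref{thm:oracle} with $\tilde s=s'$ gives the claim. \qed

Let us recall why \eqref{eq:osl} holds for $p'\propto e^{-U+V}$, where $U$ is $\alpha$-strongly convex and $V$ oscillates by at most $b$ between points at distance at most one; see \citet{bp} and \citet{ste26} for sharper estimates. We have $|V(x)-V(y)|\le b(1+|x-y|)$, so the $b$-Lipschitz function $V_1(x)=\inf_yV(y)+b|x-y|$ satisfies $0\le V-V_1\le b$. Without $V$, the posterior at time $t$ is $(\alpha+t)$-strongly log-concave. The factor $e^{V_1}$ moves it by at most $b/(\alpha+t)$ in $W_2$, by the Talagrand and log-Sobolev inequalities. The factor $e^{V-V_1}$ multiplies variances by at most $e^b$. Thus
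\[
\|A(t,\theta)\|_\op\le e^b\Big(\frac1{\sqrt{\alpha+t}}+\frac b{\alpha+t}\Big)^2\le\frac{L(\alpha,b)}{1+t},
\]
and \eqref{eq:osl} follows from \eqref{eq:tweedie}.

\section{Proof of Theorem~\ref{thm:lc}}\label{app:lc}

The number of samples does not depend on $p$. Conditioning $p$ on a large ball changes it arbitrarily little in total variation and in $W_2$. It is therefore enough to prove a bound $C\epsilon\sqrt d$, with probability $0.95$, for compactly supported log-concave densities with $\int xx^\top dp\preceq\frac32\Id$. One then replaces $\epsilon$ by $\epsilon/2C$.

For such $p$, the spatial derivatives of $a(t,\theta)$ are bounded, and $\theta$ is the strong solution of $d\theta_t=a(t,\theta_t)\,dt+dB_t$. We use the standard identities of stochastic localization \citep{eldan} and the Brascamp--Lieb inequality:
\begin{equation}\label{eq:sl}
da_t=A_t\,dB_t,\qquad dA_t=M_t\cdot dB_t-A_t^2\,dt,\qquad 0\prec A_t\preceq t^{-1}\Id .
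\end{equation}
Here $M_t$ is the tensor of centered third moments of the posterior. Let $\lambda_1(t)\ge\dots\ge\lambda_d(t)$ be the eigenvalues of $A_t$.

\subsection{Most eigenvalues of the covariance stay bounded}

We use the following theorem. For every isotropic log-concave vector $Y$ and every unit vector $v$,
\begin{equation}\label{eq:third}
\big|\E[(v\cdot Y)\,Y\otimes Y]\big|^2\le C .
\end{equation}
It is proved with $C=8$ by \citet{letwin}. It also follows by applying the dimension-free Poincar\'e inequality of \citet{bkl} or \citet{bal} to quadratic forms.

The next lemma is due to \citet{guan} and \citet{kl} in the isotropic case, up to the value of the exponent. We repeat their argument, which \eqref{eq:third} shortens, because our covariance is only bounded above.

\begin{lemma}\label{lem:guan}
For all $t>0$, we have $\frac1d\sum_i\PP(\lambda_i(t)>3)\le C\exp(-t^{-1/4}/4)$.
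\end{lemma}

\begin{proof}
We may assume $t\le1/16$. In an eigenbasis of $A_r$, the bound \eqref{eq:third} for the whitened posterior reads $\sum_{j,l}M_{ijl}^2/(\lambda_i\lambda_j\lambda_l)\le C$ for each $i$. Let $f\in C^2$ be increasing, with $f''$ nonnegative and nondecreasing. By It\^o's formula and \eqref{eq:sl},
\begin{equation}\label{eq:ito}
\frac{d}{dr}\E\tr f(A_r)\le\frac12\,\E\sum_{i,j,l}M_{ijl}^2\,\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j}\le C\,\E\sum_i\lambda_i^3f''(\lambda_i).
\end{equation}
For the last step, bound the divided difference by $f''$ at the largest of $\lambda_i,\lambda_j,\lambda_l$, and use the symmetry of $M$ to put that eigenvalue first.

Let $g(y)=e^y$ for $y\le0$ and $g(y)=1+y+y^2/2$ for $y\ge0$. For $u=0,1,2,\dots$, put
\[
r_u=t^{2^u},\qquad f_u(\lambda)=g\big(r_u^{-1/2}(\lambda-2-r_u^{1/4})\big),\qquad y_u=\frac1d\,\E\tr f_u(A_{r_u}).
\]
For $0\le\lambda\le6$ we have $\lambda^3f_u''\le216f_u/r_u$, and for $\lambda\ge6$ we have $\lambda^3f_u''\le8\lambda f_u$. Since $\lambda_i(r)\le1/r$, \eqref{eq:ito} shows that $\E\tr f_u(A_r)$ grows at rate at most $C/r$ on $[r_{u+1},r_u]$. By considering the two sides of $\lambda=2+r_{u+1}^{1/4}$, we also see that $f_u\le\exp(-r_u^{-1/4}/2)+f_{u+1}$. Hence, for a universal $C_1$,
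\[
y_u\le r_u^{-C_1}\big(\exp(-r_u^{-1/4}/2)+y_{u+1}\big).
\]
Iterating gives, for every $v$,
\[
y_0\le\sum_{u<v}r_u^{-2C_1}\exp(-r_u^{-1/4}/2)+r_v^{-C_1}y_v .
\]
The sum is at most $C\exp(-t^{-1/4}/4)$. The last term tends to $0$ as $v\to\infty$. Indeed, $A_r$ and the coefficients in \eqref{eq:sl} are bounded, and $\lambda_1(0)\le3/2$, so $\PP(\lambda_1(r)>7/4)\le C_pe^{-c_p/r}$ with constants depending on $p$. Finally, $f_0\ge1$ on $[3,\infty)$.
\end{proof}

\subsection{Regularity of the denoiser as a function of the noise}

Let $\Phi_{r,t}$ solve $\partial_t\Phi_{r,t}=A_t\Phi_{r,t}$ with $\Phi_{r,r}=\Id$. For $r\le t$, the Malliavin derivative of $a_t$ with respect to $B$ is $\mathsf D_ra_t=A_t\Phi_{r,t}$. The next lemma is an $L^m$ version of an estimate of \citet{kl}.

\begin{lemma}\label{lem:mall}
For every $m\ge2$ and $0<r\le t$, we have $\|A_t\|_m\le Cm^4$ and $\|\mathsf D_ra_t\|_m\le\min(1/r,\,C_2m^8)$, where $C_2\ge1$ is universal.
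\end{lemma}

\begin{proof}
By Lemma~\ref{lem:guan} and \eqref{eq:sl},
\[
\|A_t\|_m^m\le3^m+Ct^{-m}\exp(-t^{-1/4}/4)\le(Cm^4)^m .
\]
By \eqref{eq:sl} again, $\|\Phi_{r,t}\|_\op\le t/r$, so $\|\mathsf D_ra_t\|_\op\le1/r$. This settles the case $r\ge1$.

Let $r\le t\le1$. Apply Horn's inequality for singular values of products to a product approximation of $\Phi_{r,t}$. It shows that the singular values of $\Phi_{r,t}$ are log-majorized by the numbers $\exp\int_r^t\lambda_i$. Therefore
\[
\|\Phi_{r,t}\|_m^m\le\frac1d\sum_i\E e^{m(3+G_i)},\qquad G_i=\int_0^1\mathbf 1_{\{\lambda_i(u)>3\}}\frac{du}{u}.
\]
If $G_i>y+1$ with $y\ge0$, the part of this integral over $[0,e^{-y}]$ exceeds $1$. Markov's inequality and Lemma~\ref{lem:guan} then give
\[
\frac1d\sum_i\PP(G_i>y+1)\le C\int_0^{e^{-y}}\exp(-u^{-1/4}/4)\,\frac{du}u\le C\exp(-e^{y/4}/4).
\]
Integrating this tail yields $\|\Phi_{r,t}\|_m\le Cm^4$. By H\"older's inequality, $\|\mathsf D_ra_t\|_m\le\|A_t\|_{2m}\|\Phi_{r,t}\|_{2m}\le Cm^8$. If $r\le1\le t$, write $\mathsf D_ra_t=(A_t\Phi_{1,t})\Phi_{r,1}$ and use $\|A_t\Phi_{1,t}\|_\op\le1$.
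\end{proof}

\subsection{Conclusion}

Run the algorithm of Section~\ref{sec:algo} with $T=\epsilon^{-2}$ and $\delta=\epsilon^{C_3}$, for a large universal constant $C_3$. Then $\Delta\le2T\delta$, $T\Delta\le1$ and $C_2m^8\Delta\le1$. For $t<T$, let $\underline t$ be the largest $t_i\le t$, and define $F_t$ by
\[
F_t(\bar\xi)=\E[a_{\underline t}\mid\bar\xi\,].
\]
It depends only on the blocks contained in $[0,t]$. For such a block, $\partial_iF_t(\bar\xi)=\Delta^{-1/2}\,\E[\int_{t_{i-1}}^{t_i}\mathsf D_ra_{\underline t}\,dr\mid\bar\xi\,]$. By Jensen's inequality and Lemma~\ref{lem:mall}, $\|\partial_iF_t\|_m\le\sqrt\Delta\,\ell_i$ with $\ell_i=\min(1/t_{i-1},C_2m^8)$. Moreover,
\[
\ell_i\le\ell(r):=\min(2/r,\,C_2m^8)\qquad\text{for }r\in[t_{i-1},t_i].
\]

We now bound $\|a_t-F_t(\bar\xi)\|_2$. First, $\|a_t-a_{\underline t}\|_2^2=\int_{\underline t}^t\|A_r\|_2^2\,dr\le C\Delta$. Next, $\partial_r\mathsf D_ra_{\underline t}=-(\mathsf D_ra_{\underline t})A_r$. H\"older's inequality and Lemma~\ref{lem:mall} with exponent $4$ thus give $\|\mathsf D_ra_{\underline t}-\mathsf D_{t_i}a_{\underline t}\|_2\le C\Delta$ on the $i$-th block. Conditionally on $\bar\xi$, the Gaussian Poincar\'e inequality involves only the component of the Malliavin derivative orthogonal to the functions that are constant on blocks. Hence
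\[
\|a_{\underline t}-F_t(\bar\xi)\|_2^2\le\sum_{i:\,t_i\le t}\int_{t_{i-1}}^{t_i}\|\mathsf D_ra_{\underline t}-\mathsf D_{t_i}a_{\underline t}\|_2^2\,dr\le CT\Delta^2\le C\Delta .
\]

On the event of Proposition~\ref{prop:reg}, Proposition~\ref{prop:master} now gives
\[
e(t)\le\mathcal R(t,F_t)\le C(\sqrt\Delta+\delta m^8)+13\int_0^t\ell(r)\,e(r)\,dr .
\]
We have $\int_0^T\ell\le2+2\log(C_2m^8T)$, so Gr\"onwall's lemma yields
\[
\mathcal R(t,F_t)\le C(\sqrt\Delta+\delta m^8)(m^8T)^{26}\le C\sqrt\delta\,T^{27}m^{216}.
\]
Since $m\le C\log(1/\delta)$, the right-hand side is at most $C\delta^{1/4}\epsilon^{-54}$, which is at most $C\epsilon$ for $C_3$ large. The second part of Proposition~\ref{prop:master} at $t=T/2$ gives $W_2(\hat q_\#\gamma,p)\le C\epsilon\sqrt d$. By \eqref{eq:cost}, the number of samples and operations is at most $d^{\,\exp(C\log^2(1/\epsilon))}$. \qed

\end{document}
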